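# Menger's axioms characterize dimension in three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1929 Menger conjectured that topological dimension is the only normalized, monotone topological invariant of subsets of $\mathbb R^n$ that satisfies the countable closed sum theorem and the compactification theorem. He proved this for $n\le 2$. We prove it for $n=3$ and disprove it for every $n\ge5$. The main new tool is a rigidity theorem: every embedding into $S^n$ of the complement of a dense zero-dimensional subset of $S^n$ has an inverse that extends to a monotone map of $S^n$.

## 1. Introduction

A real-valued function $d$ on the subsets of $\mathbb R^n$ satisfies *Menger's axioms* if:

- **(M1)** $d(X')\le d(X)$ whenever $X'$ is homeomorphic to a subspace of $X$.
- **(M2)** $d(X)\le\sup_i d(X_i)$ whenever $X=\bigcup_{i=1}^\infty X_i$ with each $X_i$ closed in $X$.
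- **(M3)** Every $X\subset\mathbb R^n$ embeds in a compact $Y\subset\mathbb R^n$ with $d(Y)=d(X)$.
- **(M4)** $d(\emptyset)=-1$, and $d(I^k)=k$ for the $k$-cube, $0\le k\le n$.

Menger [12] conjectured that $\dim$ is the one and only such function.

**Previous results.** Menger proved the conjecture for $n\le2$. The problem is discussed by Hurewicz and Wallman [9], and Engelking [8, §1.12] records it as open for $n\ge3$. I know of no later result deciding it for any $n\ge 3$.

For the variant in which $d$ is defined on the subsets of all Euclidean spaces at once, Shvedov showed that cohomological dimension gives further solutions (see [8, 10]). In that variant a compactification may lie in a larger Euclidean space. The known characterizations of dimension, such as those of Alexandroff [1], Nishiura [14] and Shchepin [15], use different or additional axioms.

**New results.**

**Theorem 1.** *The only function on the subsets of $\mathbb R^3$ satisfying Menger's axioms is $\dim$.*

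**Theorem 2.** *For each $n\ge5$, Menger's axioms on $\mathbb R^n$ have either no solution or infinitely many. In particular, Menger's conjecture is false for every $n\ge5$.*

Thus the conjecture is decided for every $n\ne4$. The case $n=4$ remains open, and we do not decide which alternative holds in Theorem 2.

Theorem 2 is a short adaptation of Shvedov's idea. Theorem 1 is the main result, and it rests on the following.

**Theorem 3.** *Let $n\ge3$, let $A\subset S^n$ be dense and zero-dimensional, and put $X=S^n\setminus A$. Let $h:X\to S^n$ be any embedding, and put $Y=\overline{h(X)}$. Then $h^{-1}$ extends to a continuous surjection $\varphi:S^n\to S^n$ such that:*

1. *$\varphi^{-1}(x)=\{h(x)\}$ for $x\in X$;*
2. *$\varphi$ is constant on each component of $S^n\setminus Y$;*
3. *every fibre $F$ of $\varphi$ is connected and has $\check H^1(F;\mathbb Z_2)=0$.*

**Method.** The starting point is Nagórko's paper [13]. It proves a special case of axiom (M3) for $\dim$, an axiom that is classical in $\mathbb R^3$, and it does not treat uniqueness. Nagórko moves a set off countably many obstacles, opening a hole at each one. An infinite game, played with embeddings whose inverses are uniformly continuous, ensures that the limit is an embedding.

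We use this idea in both directions. Theorem 3 is a converse: if the obstacles form a dense zero-dimensional set, then *every* embedding of the complement has a uniformly continuous inverse, and it can only open holes at points. In dimension three, a theorem of Wright shows that all but finitely many of the resulting fibres are cellular. Copies of the frontier of one such fibre then leave only tame obstacles, and against these we play Nagórko's game.

## 2. Results used

We write $\operatorname{Fr}$ for the frontier of a set, and regard $S^n$ as $\mathbb R^n\cup\{\infty\}$. For (D1)–(D4), see [8, Chapter 1] and [9].

**(D1)** A subset of $\mathbb R^n$ or $S^n$ has dimension $n$ if and only if it has nonempty interior.

**(D2)** Every separable metric space of dimension $\le k$ embeds in a compact metric space $M$ of dimension $\le k$. Every map $M\to\mathbb R^n$ can be approximated by maps that factor through finite complexes of dimension $\le k$. If $n\ge2k+1$, the embeddings form a dense $G_\delta$ in $C(M,\mathbb R^n)$.

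**(D3)** Let $n\geq 2$ and let $A\subset S^n$ be zero-dimensional. Every point of $S^n$ has arbitrarily small open neighbourhoods whose frontiers miss $A$. If $\Omega\subset S^n$ is nonempty, open and connected, then $\Omega\setminus A$ is nonempty and connected.

**(D4)** (Sierpiński) Every subset of $\mathbb R^n$ with empty interior embeds in a nowhere dense compact subset of $\mathbb R^n$.

**(D5)** (Alexandroff [1]; see also [13, Lemma 2.2]) A two-dimensional compact subset of $\mathbb R^3$ disconnects some connected open subset of $\mathbb R^3$.

**(D6)** (Lavrentiev) A homeomorphism between subsets of complete metric spaces extends to a homeomorphism between $G_\delta$ subsets.

By (D1), (D2) and (D4), $\dim$ satisfies (M3) in $\mathbb R^3$. The other axioms are standard, so only uniqueness needs proof in Theorem 1.

A compact set $F\subset S^3$ is *cellular* if $F=\bigcap_i B_i$ for closed topological 3-cells with $B_{i+1}\subset\operatorname{int}B_i$. It is *strongly 1-acyclic over $\mathbb Z_2$* if every neighbourhood $U$ of $F$ contains a neighbourhood $V$ of $F$ such that $H_1(V;\mathbb Z_2)\to H_1(U;\mathbb Z_2)$ is zero.

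The second property follows from $\check H^1(F;\mathbb Z_2)=0$. Indeed, take a compact polyhedral neighbourhood $N\subset U$. The finite group $H^1(N;\mathbb Z_2)$ restricts to zero on some smaller neighbourhood $V$, and we dualize.

**(W)** (Wright [16]) If every fibre of a continuous surjection $S^3\to S^3$ is connected and strongly 1-acyclic over $\mathbb Z_2$, then all but finitely many fibres are cellular.

Lacher [11] proves a closely related result.

## 3. Proof of Theorem 3

All coefficients in this section are in $\mathbb Z_2$. Call an open set $V\subset S^n$ *admissible* if $\operatorname{Fr}V\subset X$. By (D3), admissible sets form a base and $X$ is dense. Since $A$ is dense, (D1) shows that compact subsets of $X$ and of $h(X)$ are nowhere dense.

Call a component $W$ of $S^n\setminus Y$ a *hole*. Its frontier lies in $Y$ and has at least two points. Indeed, if $\operatorname{Fr}W\subset\{w\}$, then $W$ contains the connected set $S^n\setminus\{w\}$, which is impossible because $Y$ is infinite.

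### Step 1. Transferring two-colourings

For $P=X$ or $P=h(X)$, consider the locally constant functions
$$u:S^n\setminus T\to\mathbb Z_2,\qquad T\subset P\text{ compact}.$$
Identify two of them if they agree where both are defined. Their domains are open and dense, so we obtain a $\mathbb Z_2$-algebra $\mathcal B(P)$.

Each element has a representative with largest domain, which we always use. The complement of this domain is a compact set $\sigma(u)\subset P$. An admissible set $V$ gives an element $1_V\in\mathcal B(X)$ with $\sigma(1_V)\subset\operatorname{Fr}V$.

If admissible sets $V_1,\dots,V_m$ cover the closure of $\{u=1\}$, then
$$u=\sum_{j=1}^m u_j,\qquad u_j=u\,1_{V_j}\prod_{l<j}(1-1_{V_l}),\qquad \sigma(u_j)\subset\overline{V_j}. \tag{1}$$

For compact $T\subset P$, Alexander duality gives
$$\{u\in\mathcal B(P):\sigma(u)\subset T\}/\text{constants}\;=\;\widetilde H^0(S^n\setminus T)\;\cong\;\operatorname{Hom}(\check H^{n-1}(T),\mathbb Z_2),$$
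naturally with respect to inclusions of compact sets. The right side is intrinsic to $T$. Hence the homeomorphisms $h:T\to h(T)$ induce a linear isomorphism
$$h_\#:\mathcal B(X)/\text{constants}\longrightarrow\mathcal B(h(X))/\text{constants},\qquad \sigma(h_\#u)=h(\sigma(u)).$$

For $x,y\in X\setminus\sigma(u)$, put
$$\Delta_{xy}(u)=u(x)-u(y),\qquad \Delta'_{xy}(u)=(h_\#u)(h(x))-(h_\#u)(h(y)).$$
Both are unchanged by adding constants, and both are additive in $u$. Steps 2 and 3 show that they are equal.

### Step 2. The two differences are proportional

We first claim that
$$\Delta_{xy}(u)=0\quad\Longrightarrow\quad\Delta'_{xy}(u)=0. \tag{2}$$
After adding a constant, assume $u(x)=u(y)=0$. Then the closure of $\{u=1\}$ misses $x$ and $y$. By (1), $u$ is a finite sum of elements $u_j$, where $\sigma(u_j)$ lies in a closed round ball $D_j$ missing $x$ and $y$.

The function $(h_\#u_j)\circ h$ is locally constant on $X\setminus D_j$, which is connected by (D3). So $\Delta'_{xy}(u_j)=0$, and summing proves (2).

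By (2), the function $(h_\#u)\circ h$ is constant on each of $X\cap\{u=0\}$ and $X\cap\{u=1\}$. Thus each nonconstant $u$ determines $c(u)\in\mathbb Z_2$ such that
$$\Delta'_{xy}(u)=c(u)\,\Delta_{xy}(u)\qquad\text{for all }x,y\in X\setminus\sigma(u).$$

Let $u,v$ be nonconstant. Each takes both values on the dense set $X\setminus(\sigma(u)\cup\sigma(v))$. Some pair of points of this set is distinguished by both functions. To see this, choose $x,y$ with $u(x)\ne u(y)$. If $v(x)=v(y)$, choose $z$ with $v(z)\ne v(x)$; then one of the pairs $(x,z)$, $(y,z)$ works.

Applying (2) to $u+v$ at such a pair gives $c(u)=c(v)$. So $c(u)=c$ is independent of $u$.

### Step 3. The constant is 1

Suppose $c=0$. For each $v\in\mathcal B(X)$, let $v^\circ$ be the representative of $h_\#v$ that vanishes on $h(X\setminus\sigma(v))$. The map $v\mapsto v^\circ$ is additive. The open set $\{v^\circ=1\}$ misses $h(X)$, so it misses $Y$.

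Each $v^\circ$ is constant on each hole $W$. If that constant is $1$, then
$$\operatorname{Fr}W\subset h(\sigma(v)), \tag{3}$$
because any other point of $\operatorname{Fr}W$ would lie in both $Y$ and $\{v^\circ=1\}$.

Fix a nonconstant $u$, for example $1_V$ for a small nonempty admissible $V$. Since $h_\#$ is injective, $u^\circ$ is nonconstant. So $u^\circ=1$ on some hole $W$.

Given $\varepsilon>0$, use (1) to write $u=\sum u_j$ with $\operatorname{diam}\sigma(u_j)<\varepsilon$. Some $u_j^\circ$ equals $1$ on $W$. By (3), $\operatorname{Fr}W\subset h(X)$ and $\operatorname{diam}h^{-1}(\operatorname{Fr}W)<\varepsilon$. Since $\varepsilon$ is arbitrary, $\operatorname{Fr}W$ has at most one point, a contradiction.

Hence $c=1$. Applied to indicator functions, this gives:

> $(*)$ For every admissible $V$ there is a locally constant function $\chi_V:S^n\setminus h(\operatorname{Fr}V)\to\mathbb Z_2$ with $\chi_V(h(x))=1_V(x)$ for all $x\in X\setminus\operatorname{Fr}V$.

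### Step 4. The inverse is uniformly continuous

If it is not, compactness gives $x_k,x_k'\in X$ with $x_k\to a$ and $x_k'\to b\neq a$, such that $h(x_k)$ and $h(x_k')$ tend to the same point $y$.

Choose admissible $V,V'$ with $a\in V$, $\overline V\subset V'$ and $b\notin\overline{V'}$. The sets $h(\operatorname{Fr}V)$ and $h(\operatorname{Fr}V')$ are disjoint. So one of $\chi_V,\chi_{V'}$ is defined and constant near $y$. But for large $k$ both functions equal $1$ at $h(x_k)$ and $0$ at $h(x_k')$, a contradiction.

Thus $h^{-1}$ extends to a continuous map $\varphi:Y\to S^n$. It is onto because $X$ is dense. If $y\in Y$ and $\varphi(y)=x\in X$, choose $x_k\in X$ with $h(x_k)\to y$. Then $x_k\to x$, so $y=h(x)$.

### Step 5. Extension over the holes

Let $W$ be a hole, and suppose that $y,y'\in\operatorname{Fr}W$ have different images. Choose an admissible $V$ with $\varphi(y)\in V$ and $\varphi(y')\notin\overline V$. Then $y,y'\notin h(\operatorname{Fr}V)$. Approximating them by points of $h(X)$ gives $\chi_V(y)=1$ and $\chi_V(y')=0$. This is impossible, since $\chi_V$ is constant on $W$ and continuous at $y$ and $y'$.

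So $\varphi(\operatorname{Fr}W)$ is a single point $a_W$. As $\operatorname{Fr}W$ has at least two points, Step 4 shows that $a_W\in A$. Define $\varphi=a_W$ on $W$.

This extension is continuous. We need only consider points $y_k$ in holes $W_k$ that converge to some $y\in Y$. A shortest geodesic from $y_k$ to $y$ meets $\operatorname{Fr}W_k$ in a point $y_k'$. Then $y_k'\to y$, and $\varphi(y_k)=\varphi(y_k')\to\varphi(y)$. Assertions 1 and 2 of the theorem follow.

### Step 6. The fibres

Let $\Omega$ be an open round ball. The connected set $h(X\cap\Omega)$ is dense in $Y\cap\varphi^{-1}(\Omega)$. The rest of $\varphi^{-1}(\Omega)$ consists of holes whose nonempty frontiers lie in $Y\cap\varphi^{-1}(\Omega)$. So $\varphi^{-1}(\Omega)$ is connected. Each fibre is a decreasing intersection of the closures of such sets, and is therefore connected.

Consequently $\varphi_*\mathbb Z_2$ is the constant sheaf. Let $\mathcal H=R^1\varphi_*\mathbb Z_2$. Since $\varphi$ is proper, the stalk of $\mathcal H$ at $a$ is $\check H^1(\varphi^{-1}(a))$. In particular, the stalks vanish on $X$. The Leray spectral sequence gives an exact sequence
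$$H^1(S^n)\longrightarrow\Gamma(S^n,\mathcal H)\longrightarrow H^2(S^n).$$
As $n\ge3$, we get $\Gamma(S^n,\mathcal H)=0$.

Represent any germ of $\mathcal H$ at $a$ by a section $s$ over an open set $\Omega$. Choose an admissible $V$ with $a\in V\subset\overline V\subset\Omega$. The section $s$ vanishes at each point of $\operatorname{Fr}V\subset X$, hence on a neighbourhood of $\operatorname{Fr}V$. So $s|_V$ extends by zero to a global section, which must be zero. Thus every stalk vanishes. This proves assertion 3. ∎

## 4. Avoiding tame obstacles

Call a compact set $C\subset\mathbb R^3$ *tame* if each of its points lies in the interior of arbitrarily small closed topological 3-cells whose frontiers miss $C$. The next lemma is a standard squeezing argument for such sets; compare Bing [2].

**Lemma 4.** *Let $C\subset\mathbb R^3$ be tame, let $M\subset\mathbb R^3$ be compact and nowhere dense, and let $\varepsilon>0$. Some homeomorphism of $\mathbb R^3$ moves every point less than $\varepsilon$ and moves $M$ off $C$.*

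*Proof.* Let $0<\delta<\varepsilon/24$. Divide $\mathbb R^3$ into a grid of closed cubes of side $\delta$. Colour them with eight colours, according to the parities of their coordinates. Distinct cubes of one colour are at distance at least $\delta$.

Cover $C$ by the interiors of 3-cells $B_1,\dots,B_m$ of diameter less than $\delta/3$ whose frontiers miss $C$. Assign to each cell a cube that it meets, and number the cells so that those of each colour are consecutive. The set
$$E=M\cup\bigcup_j\operatorname{Fr}B_j$$
is closed and nowhere dense.

Starting with $C_0=C$, we construct homeomorphisms $g_j$ supported in $B_j$ such that $C_j=g_j(C_{j-1})$ satisfies
$$C_j\subset\bigl(C\setminus(B_1\cup\dots\cup B_j)\bigr)\cup(\mathbb R^3\setminus E).$$
By induction, $C_{j-1}$ misses $\operatorname{Fr}B_j$. So $C_{j-1}\cap B_j$ is a compact subset of $\operatorname{int}B_j$. Identify $B_j$ with a round ball, and let $g_j$ squeeze this compact set towards a point of $\operatorname{int}B_j\setminus E$, until it misses $E$, keeping the boundary fixed. This completes the induction.

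The composition $g=g_m\circ\dots\circ g_1$ satisfies $g(C)\cap M=\emptyset$. The factors of one colour are supported in the pairwise disjoint $\delta/3$-neighbourhoods of the cubes of that colour, and they preserve each such neighbourhood. Together they move points less than $3\delta$. Hence $g$ and $g^{-1}$ move points less than $24\delta$, and $g^{-1}$ is the required homeomorphism. ∎

**Proposition 5.** *If $C_1,C_2,\dots\subset\mathbb R^3$ are tame, then every subset of $\mathbb R^3$ of dimension at most two embeds in $\mathbb R^3\setminus\bigcup_iC_i$.*

*Proof.* By (D1) and (D4), it suffices to embed a nowhere dense compact set $M$. We play the game of [13, §3], with Lemma 4 as the move.

Let $f_0$ be the inclusion of $M$. At stage $i\geq 1$, put
$$\varepsilon_i=2^{-i-1}\min\{1,\eta_1,\dots,\eta_{i-1}\}.$$
Compose $f_{i-1}$ with a homeomorphism from Lemma 4 to obtain an embedding $f_i$ with $\|f_i-f_{i-1}\|\le\varepsilon_i$ and $f_i(M)\cap C_i=\emptyset$. Its image is again nowhere dense. By compactness, choose $\eta_i>0$ such that
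$$\operatorname{dist}(f_i(M),C_i)\ge\eta_i,\qquad |f_i(x)-f_i(y)|\ge\eta_i\ \text{ whenever }|x-y|\ge1/i.$$

The maps $f_i$ converge uniformly to a map $f$ with $\|f-f_i\|\le\eta_i/4$ for all $i\ge1$. Hence $f$ is injective and its image misses every $C_i$. Since $M$ is compact, $f$ is an embedding. ∎

## 5. Proof of Theorem 1

Call a nonempty family $\mathcal C$ of subsets of $\mathbb R^n$ a *Menger class* if:

- **(C1)** every subset of $\mathbb R^n$ that embeds in a member is a member;
- **(C2)** a countable union of members, each closed in the union, is a member;
- **(C3)** every member embeds in a compact member.

A real-valued function satisfies (M1)–(M3) exactly when all its nonempty sublevel families $\{X:d(X)\le t\}$ are Menger classes. Put
$$\mathcal D_k=\{X\subset\mathbb R^n:\dim X\le k\}.$$

**Lemma 6.** *Every member of a Menger class is contained in a member of the form $\mathbb R^n\setminus\bigcup_{i=1}^\infty C_i$, with each $C_i$ compact.*

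*Proof.* Embed the given member in a compact member. By (D6), the embedding extends to an embedding of a $G_\delta$ subset of $\mathbb R^n$ in that compact member. This $G_\delta$ set is a member by (C1), and its complement is $\sigma$-compact. ∎

**Lemma 7.** *Let $\mathcal C$ be a Menger class in $\mathbb R^n$, and let $k\geq0$ with $n\ge2k+1$. Suppose that $\mathcal C$ contains a $k$-cube, or that $k=1$ and $\mathcal C$ contains a nondegenerate continuum. Then $\mathcal D_k\subset\mathcal C$.*

*Proof.* In the first case, let $X$ be the union of all simplices of dimension $\le k$ with rational vertices. In the second case, for distinct $a,b\in\mathbb Q^n$, choose a similar copy $Z_{ab}$ of the continuum that contains $a$ and $b$ and has diameter $|a-b|$, and let $X=\bigcup Z_{ab}$.

In both cases $X\in\mathcal C$. Lemma 6 gives
$$X\subset G=\mathbb R^n\setminus\bigcup_i C_i\in\mathcal C.$$

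Let $M$ be a compact metric space with $\dim M\le k$. The maps $M\to\mathbb R^n$ that miss $C_i$ form an open subset of $C(M,\mathbb R^n)$. We claim that this subset is dense.

By (D2), any map can be approximated by a composition $M\to K\to\mathbb R^n$, where $K$ is a finite complex of dimension $\le k$. We may take the second map to be linear on simplices, to send vertices to rational points, and to send simplices to arbitrarily small sets. In the first case its image lies in $X$, and so misses $C_i$.

In the second case, replace each nondegenerate edge image $[a,b]$ by a path from $a$ to $b$ in a small connected open neighbourhood of $Z_{ab}$ that misses $C_i$. This is a small change, which proves the claim.

By (D2) and Baire's theorem, some embedding of $M$ misses every $C_i$. So every set of dimension $\le k$ embeds in $G$. ∎

We now prove a stronger form of Theorem 1, which needs no normalization.

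**Theorem 8.** *The Menger classes in $\mathbb R^3$ are exactly $\mathcal D_{-1},\mathcal D_0,\mathcal D_1,\mathcal D_2,\mathcal D_3$.*

*Proof.* These are Menger classes by §2. Let $\mathcal C$ be any Menger class, and let $k$ be the largest dimension of a member. By (C3), there is a compact $Z\in\mathcal C$ with $\dim Z=k$. We must show that $\mathcal D_k\subset\mathcal C$.

The case $k=-1$ is trivial, and the case $k=3$ follows from (D1). The cases $k=0,1$ follow from Lemma 7, because a one-dimensional compactum contains a nondegenerate continuum.

Assume $k=2$. For compact $S\subset\mathbb R^3$, put
$$N(S)=\bigcup_{q\in\mathbb Q^3}\ \bigcup_{j\ge1}\ (q+2^{-j}S).$$
If $S\in\mathcal C$, then $N(S)\in\mathcal C$. Note also that if $U$ is nonempty and open, then for each $j$ the sets $q+2^{-j}U$, $q\in\mathbb Q^3$, cover $\mathbb R^3$.

**Step 1. The class contains the frontier of a nonempty bounded open set.**

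By (D5), there is a connected open set $\Omega$ with $\Omega\setminus Z=P\sqcup Q$, where $P$ and $Q$ are nonempty and open. Since $Z$ is nowhere dense, $\overline P$ and $\overline Q$ cover $\Omega$. So they have a common point $z\in\Omega$.

Choose a closed round ball $D\subset\Omega$ with centre in $Q$ and with $z$ in its interior. Let $\iota$ be inversion in its boundary sphere. Let $r:S^3\to D$ be the identity on $D$ and equal to $\iota$ outside $D$.

The set $U=r^{-1}(P\cap D)$ is nonempty and open. It misses the open neighbourhood $r^{-1}(Q\cap D)$ of $\infty$, so it is bounded. Moreover,
$$\operatorname{Fr}U\subset r^{-1}(Z\cap D)=(Z\cap D)\cup\iota(Z\cap D)\subset\mathbb R^3.$$
By (C1) and (C2), $\operatorname{Fr}U\in\mathcal C$.

**Step 2. The class contains the frontier of a cellular set with nonempty interior.**

Let $X=N(\operatorname{Fr}U)\in\mathcal C$ and $A=S^3\setminus X$. Every point of $\mathbb R^3$ has arbitrarily small neighbourhoods $q+2^{-j}U$ whose frontiers miss $A$. Thus $\dim (A\setminus\{\infty\})\le0$, and the sum theorem gives $\dim A=0$. Since $k=2$, the member $X$ has empty interior, so $A$ is dense.

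By (C3) and (C1), there is an embedding $h:X\to\mathbb R^3$ such that $Y=\overline{h(X)}$ is a compact member of $\mathcal C$. Again because $k=2$, the set $Y$ is nowhere dense. Let $\varphi:S^3\to S^3$ be given by Theorem 3.

The preimage of any nonempty open set is nonempty and open, so it meets a component of $S^3\setminus Y$. That component lies in a single fibre. Hence the points whose fibres have nonempty interior are dense in $S^3$. In particular, there are infinitely many such fibres.

By Theorem 3 and (W), all but finitely many fibres are cellular. So we can choose a cellular fibre $F$ with nonempty interior and with $\infty\notin F$. Since $\varphi$ is locally constant off $Y$, we have $\operatorname{Fr}F\subset Y$. Therefore $\operatorname{Fr}F\in\mathcal C$.

**Step 3. The class contains $\mathcal D_2$.**

Lemma 6 gives compact sets $C_i$ with
$$N(\operatorname{Fr}F)\subset G=\mathbb R^3\setminus\bigcup_iC_i\in\mathcal C.$$
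We show that each $C_i$ is tame.

Let $z\in C_i$ and $\varepsilon>0$. Choose a copy $F'=q+2^{-j}F$, with $q\in\mathbb Q^3$, that has diameter less than $\varepsilon$ and contains $z$ in its interior. Since $C_i$ misses $\operatorname{Fr}F'$, the set
$$C_i\setminus F'=C_i\setminus\operatorname{int}F'$$
is compact and disjoint from $F'$.

As $F'$ is cellular, there is a 3-cell $B$ of diameter less than $\varepsilon$ that contains $F'$ in its interior and misses $C_i\setminus F'$. Then $z\in\operatorname{int}B$ and $\operatorname{Fr}B\cap C_i=\emptyset$. So $C_i$ is tame.

By Proposition 5, every member of $\mathcal D_2$ embeds in $G$, and hence belongs to $\mathcal C$. ∎

*Proof of Theorem 1.* Let $d$ satisfy Menger's axioms on $\mathbb R^3$, and let $\dim X=k\ge0$. By Theorem 8, a Menger class contains $X$ if and only if it contains $I^k$. Applying this to the classes $\{d\le k\}$ and $\{d\le d(X)\}$ gives $d(X)\le k$ and $k\le d(X)$. The empty set is covered by (M4). ∎

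## 6. Proof of Theorem 2

Write $L\in AE(X)$ if every map from a closed subset of $X$ to $L$ extends over $X$. We use three known facts. In the first two, $L$ is a finite connected polyhedron and all spaces are separable and metrizable.

**(E1)** The property $L\in AE(X)$ holds whenever $\dim X\le1$ (Kuratowski's extension theorem). It passes to subspaces and to countable unions of closed subspaces [7, Theorems 2.2 and 2.3].

**(E2)** If $L\in AE(X)$, then $X$ embeds in a compact metric space $Y$ with $L\in AE(Y)$. This is due to Dydak [6]; see also [3, Theorem 2.1 and Corollary 2.2].

**(E3)** For each prime $q$, the Pontryagin surface $\Pi_q$ is a two-dimensional compactum such that, for primes $p$, we have $K(\mathbb Z_p,1)\in AE(\Pi_q)$ if and only if $p\ne q$ [5, §1].

Fix $n\ge5$ and a prime $p$. Let $M_p$ be a circle with a 2-cell attached by a map of degree $p$. Define
$$\mathcal E_p=\{X\subset\mathbb R^n:M_p\times S^2\in AE(X)\}=\{X\in\mathcal D_2:M_p\in AE(X)\}.$$

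This is a Menger class. Properties (C1) and (C2) follow from (E1). For (C3), the compactum given by (E2) has dimension at most two, so it embeds in $\mathbb R^5\subset\mathbb R^n$.

We have $\mathcal D_1\subset\mathcal E_p\subset\mathcal D_2$. Also $I^2\notin\mathcal E_p$, because $M_p$ is not simply connected.

The complex $M_p$ is the 2-skeleton of a $K(\mathbb Z_p,1)$. A map from a compactum of dimension at most two into this $K(\mathbb Z_p,1)$ can be deformed into $M_p$, keeping fixed the points already mapped there. By homotopy extension, the two complexes are therefore absolute extensors for the same two-dimensional compacta. Regarding $\Pi_q$ as a subset of $\mathbb R^n$, we obtain from (E3)
$$\Pi_q\in\mathcal E_p\iff p\ne q. \tag{4}$$

Now suppose that some function $d$ satisfies Menger's axioms on $\mathbb R^n$. By Lemma 7, $d\le2$ on $\mathcal D_2$. Define
$$d_p(X)=\begin{cases}\min\{\dim X,1\},&X\in\mathcal E_p,\\ \max\{d(X),2\},&X\notin\mathcal E_p.\end{cases}$$
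Its nonempty sublevel families are
$$\{d_p\le t\}=\begin{cases}\mathcal D_{-1},&-1\le t<0,\\ \mathcal D_0,&0\le t<1,\\ \mathcal E_p,&1\le t<2,\\ \{d\le t\},&t\ge2.\end{cases}$$
All of these are Menger classes, so $d_p$ satisfies (M1)–(M3). It satisfies (M4) because $I^k\in\mathcal E_p$ exactly when $k\le1$.

By (4), $d_p(\Pi_p)=2$ and $d_p(\Pi_q)=1$ for $q\ne p$. So the functions $d_p$ are pairwise distinct, and the axioms have infinitely many solutions. ∎

## References

For Alexander duality and the Leray spectral sequence as used in §3, see [4].

1. P. Alexandroff, *Dimensionstheorie. Ein Beitrag zur Geometrie der abgeschlossenen Mengen*, Math. Ann. 106 (1932), 161–238.
2. R. H. Bing, *Tame Cantor sets in $E^3$*, Pacific J. Math. 11 (1961), 435–446.
3. A. Chigogidze, *Compactifications and universal spaces in extension theory*, arXiv:math/9908073.
4. G. E. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.
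5. A. N. Dranishnikov, *Cohomological dimension theory of compact metric spaces*, arXiv:math/0501523.
6. J. Dydak, *Cohomological dimension and metrizable spaces II*, Trans. Amer. Math. Soc. 348 (1996), 1647–1661.
7. J. Dydak, *Extension theory of infinite symmetric products*, arXiv:math/0404332.
8. R. Engelking, *Dimension Theory*, North-Holland and PWN, 1978.
9. W. Hurewicz and H. Wallman, *Dimension Theory*, Princeton University Press, 1941.
10. V. I. Kuz'minov, *Homological dimension theory*, Russian Math. Surveys 23:5 (1968), 1–45.
11. R. C. Lacher, *Some mapping theorems*, Trans. Amer. Math. Soc. 195 (1974), 291–303.
12. K. Menger, *Über die Dimension von Punktmengen III. Zur Begründung einer axiomatischen Theorie der Dimension*, Monatsh. Math. Phys. 36 (1929), 193–218.
13. A. Nagórko, *Compactifications of unstable Nöbeling spaces*, arXiv preprint, December 2017.
14. T. Nishiura, *Inductive invariants and dimension theory*, Fund. Math. 59 (1966), 243–262.
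15. E. V. Shchepin, *Axiomatics of the dimension of metric spaces*, Math. USSR-Sb. 21 (1973), 137–143.
16. A. Wright, *Mappings from 3-manifolds onto 3-manifolds*, Trans. Amer. Math. Soc. 167 (1972), 479–495.
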